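\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\grM}{\mathfrak M}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[On the square-root barrier for diagonal equations]{On the square-root barrier for diagonal equations of distinct degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k_1<\ldots<k_t=k$ be natural numbers with sum $K$, and let $\eps>0$. We show that a system of diagonal equations of degrees $k_1,\ldots,k_t$ with nonzero integer coefficients has nontrivial integer solutions whenever it has nonsingular real and $p$-adic solutions and the number of variables is at least
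$$(2+\eps)K+C(\eps)k\log k.$$
The square-root barrier $2K$ is therefore attained asymptotically for every set of degrees with $K/(k\log k)\to\infty$.

The main ingredient is the bound $P^{(1+\eps)K}$ for the $2K$-th moment of the associated Weyl sum over a set of $P^{1-o(1)}$ smooth numbers of size $P$, valid when $K\geq C(\eps)k$.
\end{abstract}
\maketitle

\section{Introduction}
A basic task of the circle method is to decide how many variables ensure that a system of diagonal equations obeys the Hasse principle. Let $1\leq k_1<\ldots<k_t$ be integers with $k=k_t\geq 2$, put $K=k_1+\ldots+k_t$, and consider
\begin{equation}\label{sys}
c_{1j}x_1^{k_j}+\ldots+c_{sj}x_s^{k_j}=0\qquad(1\leq j\leq t),
\end{equation}
where the $c_{ij}$ are nonzero integers. We call (\ref{sys}) \emph{locally soluble} if it has a nonsingular solution over $\mathbb R$ and over every $\mathbb Q_p$. One expects about $X^{s-K}$ solutions of height at most $X$, while square-root cancellation in each Weyl sum leaves an error $X^{s/2}$. The natural goal is thus $s=2K+1$. With $g_\alpha(x)=\alpha_1x^{k_1}+\ldots+\alpha_tx^{k_t}$, it would follow from the conjectured estimate
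\begin{equation}\label{conj}
\int_{\TT^t}\Big|\sum_{x\leq P}e(g_\alpha(x))\Big|^{2K}d\alpha\ll P^{K+\eps}.
\end{equation}

For the degrees $1,2,\ldots,k$ this is the main conjecture in Vinogradov's mean value theorem, proved by Bourgain, Demeter and Guth \cite{BDG} and by Wooley (see \cite{Woo19}). Wooley \cite{Woo26} has recently obtained it with the linear equation removed. Much less is known for general degrees. Square-root cancellation holds up to the moment of order $t(t+1)$ by \cite[Corollary 1.2]{Woo19}, and Vinogradov's mean value theorem handles (\ref{sys}) when $s>k(k+1)$. Smooth numbers allow a number of variables of order $tk\log k$ (see Wooley \cite{Woo97}, and Brandes and Parsell \cite{BP}). For a single equation, Chow and Dietmann \cite{CD} removed the logarithm by proving that $G(k)\ll k$ in Waring's problem, and Davidson and Wooley \cite{DW} give a constant below $6.2$ for large $k$.

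To our knowledge, for large $k$ the bound $(2+o(1))K$ was available only when the degrees fill almost all of $[1,k]$. We obtain it for all sets of degrees that are not very sparse.

\begin{thm}\label{thm1}
For every $\eps>0$ there is $C(\eps)$ with the following property. Suppose that
$$s\geq(2+\eps)K+C(\eps)k\log k$$
and that (\ref{sys}) is locally soluble. Then for every $\varrho>0$ and all large $X$, the system (\ref{sys}) has at least $X^{s-K-\varrho}$ integer solutions with $0<|x_i|\leq X$.
\end{thm}

\begin{cor}
As $K/(k\log k)\to\infty$, every locally soluble system (\ref{sys}) in at least $(2+o(1))K$ variables has a solution in nonzero integers.
\end{cor}

For the degrees $1,3,\ldots,2t-1$ this gives $(2+o(1))t^2$ variables, half of what Vinogradov's mean value theorem requires. For $\lfloor\sqrt k\rfloor$ consecutive degrees ending at $k$ it gives $(2+o(1))k^{3/2}$.

To state the underlying mean value estimates, let $\cP_j$ be the set of primes in $(2^{j-1}M,2^jM]$, and put
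$$\cA_n=\{p_1\cdots p_n:\ p_j\in\cP_j\},\qquad P=M^n.$$
Here $n$ is fixed and $M\to\infty$, so $\cA_n$ consists of $\asymp P(\log P)^{-n}$ integers of size $\asymp P$.

\begin{thm}\label{thm2}
For every $\eps>0$ there is $C(\eps)$ such that, if $K\geq C(\eps)k$ and $n$ is large in terms of $k$ and $\eps$, then for all coefficients with $|c_x|\leq1$ one has
$$\int_{\TT^t}\Big|\sum_{x\in\cA_n}c_xe(g_\alpha(x))\Big|^{2K}d\alpha\ll P^{(1+\eps)K}.$$
\end{thm}

\begin{thm}\label{thm3}
For every $\eps>0$ there is $C(\eps)$ such that, if $s\geq(2+\eps)K+C(\eps)k\log k$ and $n$ is sufficiently large, then
$$\int_{\TT^t}\Big|\sum_{x\in\cA_n}e(g_\alpha(x))\Big|^{s}d\alpha\ll P^{s-K+1/(4k)}.$$
\end{thm}

Theorem \ref{thm2} is an asymptotic form of (\ref{conj}) for smooth numbers. We do not prove (\ref{conj}) itself, and we obtain nothing new for a single equation. The constant $C(\eps)$ comes from a compactness argument and is not computed.

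We write $m*\alpha=(m^{k_1}\alpha_1,\ldots,m^{k_t}\alpha_t)$. The part of a Weyl sum with $p\mid x$ is a function of $p*\alpha$, and so is constant on fibres of $p^K$ points. If the whole sum is large at few points of each fibre, then removing the factor $p$ saves almost $p^K$ in measure. This scheme goes back to Vaughan \cite{Vau89}, and we use it in the measure-theoretic form of \cite{CD}.

The difficulty is to treat values barely above $P^{1/2}$. For this we arrange the terms of the sum in a matrix according to their residues to two moduli, and measure it in a Schatten norm. Such norms are familiar from the noncommutative $\Lambda(p)$ sets of Harcharras \cite{Har}. Either one of the moduli can be enlarged without loss, or the sum is spread over many classes modulo each power of $p$. We show that the second case occurs at only $p^{o(K)}$ points of a fibre. If the classes form a set of dimension $\theta>1/2$, then Parseval's identity confines the derivative of the phase to a set of dimension $1-\theta$, whereas a projection argument shows that it has dimension at least $\theta$. The latter argument is a $p$-adic relative of the restricted projection theorem of Gan, Guo and Wang \cite{GGW}. We prove what is needed directly, from the ideas behind Kaufman's projection theorem \cite{Kau} and Shearer's inequality \cite{CGFS}.

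Section \ref{sec2} contains two information inequalities. The estimates on a fibre are formulated in Section \ref{sec3} and proved in Section \ref{sec4}. We deduce Theorems \ref{thm2} and \ref{thm3} in Sections \ref{sec5} and \ref{sec6}, and apply the circle method in Section \ref{sec7}. In estimates involving $p$, $M$ or $X$, implicit constants may depend on all fixed parameters, including $n$.

\section{Information inequalities}\label{sec2}
In this section $k$ is fixed and $p\to\infty$ through the primes. For random variables, or partitions, $X$ and $Y$ on a finite probability space, let $\pi(X\mid Y)$ be the conditional probability of the value taken by $X$, given the value taken by $Y$. This is itself a random variable, and we put
$$\cI(X\mid Y)=-\log_p\pi(X\mid Y).$$
The chain rule holds pointwise. We say that an inequality holds \emph{typically} if it holds up to an error $o(1)$ with probability $1-o(1)$. By Markov's inequality, if $W\geq0$ and $\EE W\ll1$, then typically $\log_pW\leq0$. Taking $W=\pi(X\mid Y)/\pi(X\mid Y,Y')$ and $W=1/(N\pi(X\mid Y))$, we find that typically
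\begin{equation}\label{basic}
\cI(X\mid Y,Y')\leq\cI(X\mid Y)\leq\log_pN,
\end{equation}
provided that $X$ takes at most $N$ values for each value of $Y$.

\begin{lem}\label{lem21}
Let $\mathcal V\subset\FF_p[Y]$ be a space of polynomials of degree less than $k$, with $\dim\mathcal V\leq d$, where $1\leq d\leq k$. Let $Z\in\mathcal V$ and $y\in\FF_p$ be random, not necessarily independent. For $1\leq m\leq k$ put
$$V_m=(Z(y),Z'(y),\ldots,Z^{(m-1)}(y)),\qquad J_m=\cI(Z)-\cI(Z\mid y,V_m).$$
Then, uniformly in the distribution of $(Z,y)$, one typically has
\begin{gather}
J_1\geq\min\big(\cI(Z),\cI(y\mid Z)\big),\label{kauf}\\
\min\big(\cI(y\mid Z),\ \cI(Z)/\lceil d/m\rceil-J_m\big)\leq0.\label{shear}
\end{gather}
\end{lem}
\begin{proof}
Note that $p^{-J_m}=\pi(y,V_m)/\pi(y\mid Z)$. Let $\rho$ be the total probability of the polynomials that agree with $Z$ at $y$. Distinct polynomials agree at fewer than $k$ points, so
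$$\EE\,\frac{\rho-\pi(Z)}{\pi(y\mid Z)}\leq k.$$
Summing first over the $Z$ with given $(y,V_1)$ gives $\EE(p^{-J_1}/\rho)\leq1$. These two bounds imply (\ref{kauf}).

For (\ref{shear}), fix $\delta>0$ and put $b=\lceil d/m\rceil$. Call $(Z,y)$ bad if $\cI(y\mid Z)\geq\delta$ and $J_m\leq\cI(Z)/b-\delta$, and let $\varpi$ be the probability of this event. Sample $y_1,\ldots,y_b$ independently given $Z$. By Jensen's inequality, all the pairs $(Z,y_l)$ are bad with probability at least $\varpi^b$.

Since $p>k$, linearly independent elements of $\mathcal V$ have a nonzero Wronskian. On any subspace $\mathcal W$, the map $Z\mapsto V_m$ therefore has rank $\min(m,\dim\mathcal W)$ for all but $k^2$ values of $y$. Apply this to the successive kernels. It follows that, with probability at least $\varpi^b-O(p^{-\delta})$, all the pairs are bad and the maps belonging to $y_1,\ldots,y_b$ are jointly injective on $\mathcal V$. On this event
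$$\frac{\prod_{l\leq b}\pi(y_l,V_m(y_l))}{\pi(Z,y_1,\ldots,y_b)}\geq p^{b\delta}.$$
By injectivity, the integral of the left side over the event is at most $1$. Hence $\varpi^b\ll p^{-\delta}$.
\end{proof}

\section{Exponential sums on a fibre}\label{sec3}
Let $U_p=\{u\in\TT^t:p*u=0\}$, a group of order $p^K$. For finitely many vectors $c_x$ in a Hilbert space and $u\in U_p$, put
$$F(u)=\sum_xc_xe(g_u(x)),\qquad F_{a,j}(u)=\sum_{x\equiv a\,(p^j)}c_xe(g_u(x)),$$
and $E_j(u)=\sum_{a\bmod p^j}|F_{a,j}(u)|^2$. We count the points $u$ at which, for a suitable $\Lambda=\Lambda(u)>0$, one has
\begin{equation}\label{spread}
E_j(u)\leq p^{\gamma-\theta j}\Lambda^2\qquad(1\leq j\leq k).
\end{equation}
In the next two statements $p$ is large in terms of the degrees and the parameters, independently of $F$.

\begin{prop}\label{propA}
Let $\theta>1/2$ and $\gamma,\delta,\kappa>0$. There is $C_1=C_1(\theta,\gamma,\delta,\kappa)$ such that the following holds when $K\geq C_1k$. At most $p^{\kappa K}$ points $u\in U_p$ admit $\Lambda>0$ for which (\ref{spread}) holds and $|F_{a,1}(u)|\geq\Lambda$ for at least $p^\delta$ classes $a$ modulo $p$.
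\end{prop}

\begin{prop}\label{propB}
There is an absolute constant $C_0$ with the following property. Let $0<\beta\leq1/8$, $0\leq\gamma\leq3/4$ and $\theta=1-\beta$. Then at most $p^{C_0(\beta^2K+(\beta+\gamma)k)}$ points $u\in U_p$ satisfy (\ref{spread}) with $\Lambda=|F(u)|>0$.
\end{prop}

Fix the degrees and the parameters. Consider primes $p\to\infty$ and sums $F$ for which the set $A$ counted in one of the propositions is nonempty. Choose $u\in A$ uniformly, and then choose $a=a_0+a_1p+\ldots+a_{k-1}p^{k-1}$ one digit at a time. The class $a$ modulo $p^{j+1}$ is chosen within its class modulo $p^j$ with probability proportional to $|F_{a,j+1}(u)|$. The only exception is that, for Proposition \ref{propA}, the digit $a_0$ is uniform among the classes with $|F_{a,1}(u)|\geq\Lambda$. By the triangle inequality,
\begin{equation}\label{seed}
\pi(a\bmod p^j\mid u)\leq|F_{a,j}(u)|/\Lambda\qquad(1\leq j\leq k).
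\end{equation}
We define
\begin{gather*}
\tau_j=\cI(a_j\mid u,a\bmod p^j),\qquad\Theta(j)=\tau_0+\ldots+\tau_{j-1},\\
d_l=\cI(p^{l-1}u\mid p^lu),\qquad t_l=\#\{j:k_j\geq l\}.
\end{gather*}

Now fix $H$ with $1\leq H\leq k$. A \emph{box} is a pair $(r,h)$, with row $0\leq r<k$ and depth $0\leq h<H$. For $0\leq j\leq k$, a \emph{$j$-diagram} is a set of boxes $\lambda=\{(r,h):h<\lambda_r\}$ with
$$0\leq\lambda_r-\lambda_{r+1}\leq j\qquad(0\leq r<k-1).$$
It determines a partition $\Pi(j,\lambda)$ of the sample space. Namely, $(u,a)$ and $(u',a')$ lie in the same atom when $a\equiv a'\pmod{p^j}$, the polynomial $G=p^Hg_{u-u'}$ has integer coefficients, and
\begin{equation}\label{cell}
p^{\lambda_r}\mid G^{(r+1)}(a)\qquad(0\leq r<k).
\end{equation}
Here $G$ is defined modulo $p^H$. By Taylor's formula, (\ref{cell}) depends only on $a$ modulo $p^j$. Put
$$\Psi_j(\lambda)=\cI\big(\Pi(j,\lambda)\mid\Pi(0,\emptyset)\big)-\Theta(j).$$

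For $i\geq1$, let $\prec_i$ order the boxes by increasing $h+ir$, with larger $r$ first in case of a tie. Its initial segments are $i$-diagrams. Let $\eta_i(r,h)$ be the increment of $\Psi_i$ when $(r,h)$ is added to its predecessors. Let $\prec_0$ order the boxes by increasing $h$, with smaller $r$ first in case of a tie. Its initial segments are $1$-diagrams, and we write $\eta_j^*(r,h)$ for the increments of $\Psi_j$ along $\prec_0$.

We shall show that the finitely many relations in the next lemma hold typically. For each $p$ we may then choose a sample point at which they all hold up to $o(1)$, and pass to a subsequence on which all the quantities converge. The same letters denote the limits.

\begin{lem}\label{lem31}
The limits have the following properties, for each $H$.
\begin{enumerate}
\item[(a)] One has $0\leq\tau_j\leq1$, $\tau_0>0$ and $\Theta(j)\geq\theta j-\gamma$. Moreover $d_l\leq t_l$ and $\sum_ld_l=\lim\log_p|A|$.
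\item[(b)] If $\lambda\subset\lambda'$ are $j$-diagrams and $\mu$ is a $j'$-diagram with $j'\geq j$, then
$$0\leq\Psi_{j'}(\lambda'\cup\mu)-\Psi_{j'}(\lambda\cup\mu)\leq\Psi_j(\lambda')-\Psi_j(\lambda)\leq|\lambda'\setminus\lambda|.$$
Also $\Psi_0(\emptyset)=0$. The difference $\Psi_{j+1}(\lambda)-\Psi_j(\lambda)$ lies in $[0,1]$, and vanishes when $\lambda$ contains every box.
\item[(c)] Let $i<k$, let $\lambda$ be an $i$-diagram, and let $\lambda'=\lambda\cup\{(r,h)\}\neq\lambda$ be an $(i+1)$-diagram. Let $\lambda''$ be the $i$-diagram obtained by adding to $\lambda$ all boxes $(r+\nu,h-i\nu)$ with $\nu\geq0$. Put
$$D=\Psi_i(\lambda'')-\Psi_i(\lambda),\qquad R=\Psi_{i+1}(\lambda'')-\Psi_{i+1}(\lambda').$$
Then $R\leq\max(0,D-\tau_i)$. If $\tau_i>0$ and $|\lambda''\setminus\lambda|=2$, then $R\leq D/2$.
\item[(d)] For $1\leq j,m\leq k$ and $1\leq w\leq H$ one has
$$\Psi_j(\emptyset)+\sum_{r<m}\sum_{h<w}\eta_j^*(r,h)\geq\sum_{H-w<l\leq H}\frac{d_l}{\lceil t_l/m\rceil}.$$
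\item[(e)] For $1\leq i\leq H$ one has
$$\Psi_i(\emptyset)+\sum_{h<H-i}\eta_i(0,h)\leq(1-\theta)H+\gamma.$$
\end{enumerate}
\end{lem}
\begin{proof}
By (\ref{spread}) and (\ref{seed}) one has $\EE p^{-\Theta(j)}\leq p^{\gamma-\theta j}$. Thus $\Theta(j)\geq\theta j-\gamma$. In the two settings we have $\tau_0\geq\delta$ and $\tau_0\geq\theta-\gamma\geq1/8$ respectively. The rest of (a) follows from (\ref{basic}) and the chain rule. So does (b), because $\Pi(j',\lambda'\cup\mu)$ is the common refinement of $\Pi(j,\lambda')$ and $\Pi(j',\lambda\cup\mu)$, and
$$\Psi_{j+1}(\lambda)-\Psi_j(\lambda)=\cI(a_j\mid\Pi(j,\lambda))-\tau_j.$$
When $\lambda$ contains every box, an atom of $\Pi(j,\lambda)$ determines $u$.

For (c), condition on an atom of $\Pi(i,\lambda)$. Let $b$ be its class modulo $p^i$, and form $G$ relative to a fixed $u'$ in the atom. Put $y=a_i$ and
$$Z(Y)=p^{-h}G^{(r+1)}(b+p^iY)\bmod p.$$
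By (\ref{cell}) this is well defined, and the coefficient of $Y^\nu$ vanishes unless $(r+\nu,h-i\nu)\in\lambda''\setminus\lambda$. The variables $Z$, $(y,Z(y))$ and $(y,Z)$ induce the partitions $\Pi(i,\lambda'')$, $\Pi(i+1,\lambda')$ and $\Pi(i+1,\lambda'')$. Hence $\cI(Z)=D$ and $J_1=D-R$. Since typically $\cI(y\mid Z)\geq\tau_i$, Lemma \ref{lem21} gives (c).

For (d), let $l=H-h$ and condition on $p^lu$. This is the partition given by the $0$-diagram of all boxes of depth less than $h$. The polynomial $Z=p^{-h}G'\bmod p$ lies in a space of dimension $t_l$, and $\cI(Z)=d_l$. By (\ref{shear}) with $y=a_0$, and then (b),
$$\sum_{r\geq m}\eta_j^*(r,h)\leq d_l-d_l/\lceil t_l/m\rceil.$$
By (b), the numbers $d_{H-h}-\sum_r\eta_j^*(r,h)$ are nonnegative, and their sum over $h<H$ is $\Psi_j(\emptyset)$. Summing over $h<w$ gives (d).

For (e), condition on an atom of $\Pi(i,\emptyset)$, with class $b$ modulo $p^i$. For $i\leq j\leq H$, let $S_j(u)$ be the part of $E_j(u)$ coming from classes congruent to $b$. Let $h<H-i$ and $j=H-h-1$, and let $\lambda$ be the set of predecessors of $(0,h)$ in $\prec_i$. Then $\lambda_0=h$, and $\lambda_r\geq h+1-ir$ for $r\geq1$. On an atom of $\Pi(i,\lambda)$, Taylor's formula therefore gives
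$$G(x+p^jz)\equiv G(x)+p^{H-1}\xi z\pmod{p^H}\qquad(x\equiv b\bmod p^i),$$
where $\xi=p^{-h}G'(b)\bmod p$. Thus $S_{j+1}$ is constant on the atom and $S_j$ is a function of $\xi$. By Parseval's identity modulo $p$, the sum of this function over the values of $\xi$ is at most $pS_{j+1}$. As $p^{-\eta_i(0,h)}$ is the conditional probability of $\xi$, we obtain
$$\EE\big(S_jp^{\eta_i(0,h)}\mid\Pi(i,\lambda)\big)\leq pS_{j+1}.$$
Write $N=\sum_{h<H-i}\eta_i(0,h)$. Iterating, and noting that $S_H$ depends only on $b$ and $p^Hu$, we get
$$\EE\,\frac{S_ip^N}{p^{H-i}S_H}\leq1,\qquad\EE\,\frac{S_H}{E_H\,\pi(b\mid p^Hu)}\leq1.$$
Here $\pi(b\mid p^Hu)=p^{-\Theta(i)-\Psi_i(\emptyset)}$. Also $S_i\geq\Lambda^2p^{-2\Theta(i)}$ by (\ref{seed}). Together with (\ref{spread}), this shows that typically
$$\Psi_i(\emptyset)+N\leq(1-\theta)H+\gamma+\Theta(i)-i.$$
Since $\Theta(i)\leq i$, part (e) follows.
\end{proof}

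\section{Projection estimates}\label{sec4}
We now bound $\sum_ld_l$ by means of Lemma \ref{lem31}, whose parts we cite as (a)--(e).

\begin{proof}[Proof of Proposition \ref{propB}]
It suffices to show that $\sum_ld_l\ll\beta^2K+(\beta+\gamma)k$ with an absolute constant. Let $H\geq2$, and put $w=\lfloor H/2\rfloor$, $j=H-w$ and $B=\beta H+\gamma$.

Start with $\lambda=\emptyset$ and $i=0$. At step $h=0,\ldots,w-1$ we have an $i$-diagram $\lambda$ with $\lambda_0=h$ and $i\leq h$, and we apply (c) to the box $(0,h)$. If $R=0$, replace $(\lambda,i)$ by $(\lambda'',i)$. Otherwise replace it by $(\lambda',i+1)$.

In the first case $\Psi_i(\lambda)$ does not decrease. In the second it increases by at least $D-R\geq\tau_i$. The predecessors of $(0,h)$ in $\prec_j$ all lie in row $0$, so by (b) the quantity $\Psi_j(\lambda)$ increases by at most $\eta_j(0,h)$ in either case. At the end, (e) gives
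$$\Theta(i)\leq\Psi_i(\lambda)\leq\Psi_j(\lambda)\leq B,$$
and hence $i\leq3B$.

The final diagram has $\lambda_r\geq w-ir$. It therefore contains all boxes with $h<w/2$ and $r<m$, where $m=\min(k,\lceil w/(2i)\rceil)$, or $m=k$ if $i=0$. Adding its boxes in the order $\prec_0$, we find by (b) that $\Psi_j(\lambda)\geq\Psi_j(\emptyset)+\sum_\lambda\eta_j^*$. Since $w\geq H/3$, part (d) yields
$$\sum_{5H/6<l\leq H}d_l\leq B+18B^2H^{-1}t_{\lceil5H/6\rceil}.$$
Sum this over $H=k,\lfloor5k/6\rfloor,\ldots$, each value being the integer part of $5/6$ times the previous one. Along this sequence $\sum Ht_{\lceil5H/6\rceil}\ll K$, so $\sum_{l\geq2}d_l\ll\beta^2K+(\beta+\gamma)k$.

It remains to bound $d_1$. If $\gamma>1/4$ then $d_1\leq t\leq4\gamma k$. Otherwise we use the Hal\'asz--Montgomery argument (see \cite{Mon}). Let $A'$ be a subset of $A$ on which $pu$ is constant, so that $E_1$ is constant too. Weil's bound for the entries of the Gram matrix gives
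$$|A'|p^{1-\beta-\gamma}E_1\leq\sum_{u\in A'}|F(u)|^2\leq(p+k\sqrt p\,|A'|)E_1.$$
As $\beta+\gamma\leq3/8$, it follows that $|A'|\ll p^{\beta+\gamma}$, and so $d_1\leq\beta+\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propA}]
Suppose the proposition is false. Then there is a sequence of sets of degrees with $K/k\to\infty$, each carrying limits as in Lemma \ref{lem31} with $\sum_ld_l\geq\kappa K$. All limits below are taken along this sequence or its subsequences.

\emph{Step 1: the choice of $H$.} Put $m_0=\lfloor\kappa K/(8k)\rfloor$. Call $l$ rich if $l\geq m_0$, $t_l\geq m_0$ and $d_l\geq\kappa t_l/2$. Let $\mathcal R(x)$ count the rich $l\leq x$. The other $l$ contribute at most $3\kappa K/4$ to $\sum d_l$, so
$$\sum_j\mathcal R(k_j)=\sum_{l\text{ rich}}t_l\geq\kappa K/4.$$
Choose $H\in[0,k]$ to maximise $\mathcal R(H)-\kappa H/8$. The maximum is positive, so $H\geq m_0\to\infty$. Every interval $(H-w,H]$ contains at least $\kappa w/8$ rich integers. By (d), for $m\leq m_0$,
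\begin{equation}\label{supply}
\sum_{r<m}\sum_{h<w}\eta_j^*(r,h)\geq\kappa^2mw/32-j.
\end{equation}

\emph{Step 2: changing the order.} Let $0\leq i<i'\leq H$. One passes from $\prec_i$ to $\prec_{i'}$ by exchanging adjacent boxes, each inverted pair once. All initial segments on the way are $i'$-diagrams, since the precedences defining such diagrams hold in both orders. Label the boxes with the increments of $\Psi_{i'}$. By (b), an exchange transfers a nonnegative amount from the box $(r,h)$ that moves later to the box $(r',h')$ that moves earlier. As the pair is inverted,
\begin{equation}\label{move}
r'<r,\qquad h'\geq h,\qquad h'+i'r'\leq h+i'r.
\end{equation}

Thus $\eta_{i+1}$ is obtained from $\eta_i$ in two stages. First $\Psi_i$ is replaced by $\Psi_{i+1}$, which by (b) lowers the labels by at most $1$ in total. Then the transfers take place. Let $\phi_i(r)$ be the amount passing from rows exceeding $r$ into rows $0,\ldots,r$. These rows hold at most $(r+1)H$, so $\sum_{1\leq i<H}\phi_i(r)\leq(r+2)H$. Consequently
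\begin{equation}\label{var}
\sum_{1\leq i<H}\sum_h|\eta_{i+1}(r,h)-\eta_i(r,h)|\leq(2r+4)H.
\end{equation}

For $1\leq i\leq h<H$, the box $(r+1,h-i)$ immediately precedes $(r,h)$ in $\prec_i$. Apply (c) to $(r,h)$, with $\lambda$ the set of predecessors of $(r+1,h-i)$, and put $\zeta_i(r,h)=\eta_i(r+1,h-i)-R\geq0$. Here $D=\eta_i(r,h)+\eta_i(r+1,h-i)$, so
\begin{gather}
\min\big(\eta_i(r+1,h-i),\ \tau_i-\eta_i(r,h)\big)\leq\zeta_i(r,h),\label{dich}\\
\eta_i(r+1,h-i)\leq\eta_i(r,h)+2\zeta_i(r,h)\qquad\text{if }\tau_i>0.\label{mono}
\end{gather}
The number $\zeta_i(r,h)$ is what $(r+1,h-i)$ loses through the first stage and an immediate exchange with $(r,h)$. For fixed $r$ these exchanges involve disjoint pairs, and may be made before all others. Hence $\sum_h\zeta_i(r,h)\leq1+\phi_i(r)$, and
\begin{equation}\label{zeta}
\sum_{1\leq i<H}\sum_h\zeta_i(r,h)\leq(r+3)H.
\end{equation}

\emph{Step 3: limit measures.} Apply Helly's selection theorem to the partial sums over $i<xH$ in (\ref{var}), divided by $H$. By a diagonal argument we may choose $i_0=o(H)$, with $i_0/H$ tending to zero so slowly that for every fixed $r$
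\begin{equation}\label{stable}
\omega_r(x)=\limsup\frac1H\sum_{i_0\leq i<xH}\sum_h|\eta_{i+1}(r,h)-\eta_i(r,h)|\longrightarrow0\qquad(x\to0).
\end{equation}
We may also suppose that the measures with mass $\eta_{i_0}(r,h)/H$ at $h/H$ converge weakly to a measure $\mu_r$ on $[0,1]$. It has density at most $1$.

Fix a small $x>0$. By (a), at least $xH/4-O(1)$ integers $i\in[xH/4,xH)$ have $\tau_i>0$. By (\ref{zeta}), one of them satisfies
$$\sum_{r\leq4/x}\sum_h\zeta_i(r,h)=O_x(1).$$
We call this $i$ the slope attached to $x$, and may suppose that $i/H\to y\in[x/4,x]$. For an interval $I\subset[0,1-x]$, (\ref{mono}) gives
$$\mu_{r+1}(I)\leq\mu_r(I+y)+\omega_r(x)+\omega_{r+1}(x)\qquad(r\leq 4/x).$$
Letting $x\to0$, we see that $\mu_{r+1}\leq\mu_r$. Let $\mu=\lim_r\mu_r$.

By (\ref{move}), nothing leaves the set $\{r<m,\ h+i_0r<\xi H\}$ when we pass from $\prec_0$ to $\prec_{i_0}$. So (\ref{supply}) with $j=i_0$ gives $\sum_{r<m}\mu_r([0,\xi])\geq\kappa^2m\xi/32$. Letting $m\to\infty$ yields
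\begin{equation}\label{low}
\mu([0,\xi])\geq\kappa^2\xi/32\qquad(0\leq\xi\leq1).
\end{equation}

\emph{Step 4: $\mu$ has positive density.} Let $0\leq v<w<1$, let $i$ be the slope attached to $x$, and put
$$\mathcal D=\{(r,h):h\geq vH,\ h+ir<wH\}.$$
By (\ref{move}), no transfer leaves $\mathcal D$ as we pass from $\eta_{i_0}$ to $\eta_i$. Thus $\sum_{\mathcal D}\eta_i\geq\sum_{\mathcal D}\eta_{i_0}-i$.

For an upper bound, fix $r_0$. The rows below $r_0$ contribute at most $r_0H$. By repeated use of (\ref{mono}), row $r_0+\nu$ contributes at most
$$\sum_{vH+\nu i\leq h<wH}\eta_i(r_0,h)+O_x(1).$$
Passing to the limit gives
$$\sum_{r\geq0}\mu([v,w-ry])-y\leq r_0+\sum_{0\leq\nu\leq1/y}\big(\mu_{r_0}([v+\nu y,w])+\omega_{r_0}(x)\big).$$
Multiply by $y$, let $x\to0$, and then let $r_0\to\infty$. We obtain
$$\int_v^w(w-\xi)\,d\mu(\xi)\leq\int_v^w(\xi-v)\,d\mu(\xi).$$
After integration by parts, this says that the mean of $\xi\mapsto\mu([0,\xi])$ on any interval is at most the mean of its values at the endpoints. A continuous function with this property cannot lie strictly above a chord, and so is convex. By (\ref{low}), the density of $\mu$, and hence that of $\mu_1$, is at least $\kappa^2/32$ almost everywhere.

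\emph{Step 5: conclusion.} By (\ref{dich}), for $h+i<H$ one has
$$\eta_i(1,h)\big(\tau_i-\eta_i(0,h+i)\big)\leq\zeta_i(0,h+i).$$
Sum over $i_0\leq i<xH$ and over $h/H$ in an interval $I\subset[0,1-x]$, and divide by $xH^2$. By (a), (\ref{zeta}) and (\ref{stable}), in the limit
$$\int_I\big(\theta-x^{-1}\mu_0([\xi,\xi+x])\big)\,d\mu_1(\xi)\leq\omega_0(x)+\omega_1(x).$$
Let $x\to0$. Since $I$ is arbitrary, Lebesgue's differentiation theorem shows that the density of $\mu_0$ is at least $\theta$ at $\mu_1$-almost every point. By Step 4 it follows that $\mu_0([0,1])\geq\theta$. But (e) with $i=i_0$ gives $\mu_0([0,1])\leq1-\theta$. This contradicts $\theta>1/2$.
\end{proof}

\section{Matrix-valued Weyl sums and the proof of Theorem \ref{thm2}}\label{sec5}
Let $0<\eps<1/4$ and $\theta=1/2+\eps$, and fix an even integer $\sigma\geq1/\eps$. We write $\|\cdot\|_\sigma$ for the Schatten norm. Throughout this section we assume that
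$$K\geq\max\big(C_1(\theta,4\sigma,\eps,2\eps)k,\ 3/\eps\big),$$
and that $M$ is large. Put $Y=(2^nM)^k$ and $W_0=3|\cA_n|^{1/\sigma}Y^2$.

Let $0\leq\nu\leq n$, where $\cA_0=\{1\}$. Let $q,q'$ be natural numbers, and let the coefficients $|c_x|\leq1$ be supported on those $x\in\cA_\nu$ with $x\leq X$ and $(x,qq')=1$. We denote by $T(\alpha)$ the $q\times q'$ matrix with entries
$$T(\alpha)_{b,b'}=\sum_{\substack{x\equiv b\,(q)\\x\equiv b'\,(q')}}c_xe(g_\alpha(x)).$$

\begin{lem}\label{lem51}
Suppose that $Y^{-1}\leq q/q'\leq Y$ and $L=X/\sqrt{qq'}\geq1$. Then for all $W>0$,
$$\operatorname{meas}\{\alpha\in\TT^t:\|T(\alpha)\|_\sigma\geq WL^\theta\}\leq L^2(W_0/W)^{2K}.$$
\end{lem}
\begin{proof}
We may assume that $W>W_0$. Each row and column of $T$ contains at most $2LY^{1/2}$ terms, and the rank is at most $|\cA_n|$. Hence the set is empty if $L\leq Y$ or $\nu=0$. Otherwise we use induction, assuming the lemma whenever the value of $L$ is smaller by a factor of at least $\sqrt M$. By transposing, we may suppose that $q\leq q'$.

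Let $p$ run over the primes in $\cP_\nu$ not dividing $qq'$, and let $T_p$ be the part of $T$ with $p\mid x$. Then $T=\sum_pT_p$. Up to permutations of rows and columns, $T_p(\alpha)$ is a matrix of the same kind, with parameters $\nu-1,X/p,q,q'$, evaluated at $p*\alpha$. The map $\alpha\mapsto p*\alpha$ preserves measure. We write $T[q_1,q_1']$ for the matrix with moduli $q_1,q_1'$ formed from the terms with $p\nmid x$.

Let $N=\|T(\alpha)\|_\sigma\geq WL^\theta$. Consider first those $\alpha$ for which, for some $p$ and some $1\leq j\leq k$, one of the inequalities
\begin{equation}\label{alt}
\begin{gathered}
\|T_p\|_\sigma\geq p^{-\theta}N,\qquad\|T[qp,q'p]\|_\sigma\geq p^{-\theta}N,\\
\|T[qp^j,q']\|_\sigma\geq p^{-\theta j/2}N
\end{gathered}
\end{equation}
holds. These matrices have $L/p$, $L/p$ and $Lp^{-j/2}$ in place of $L$, and their moduli have ratio in $[Y^{-1},Y]$. The inductive hypothesis applies with the same $W$. Each inequality therefore accounts for measure at most $p^{-1}L^2(W_0/W)^{2K}$.

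Now suppose that all the inequalities (\ref{alt}) fail. We have $TT^*=\sum_pTT_p^*$, and $|\cP_\nu|$ is less than every element of $\cP_\nu$. So there is $p$ for which
\begin{equation}\label{corr}
\|TB\|_{\sigma/2}=\|TT_p^*\|_{\sigma/2}\geq N^2/p,\qquad\text{where }B=(T_p^*T_p)^{1/2}.
\end{equation}
Let $\mathfrak B_p$ be the set of these $\alpha$. On it, H\"older's inequality gives $\|T_p\|_\sigma\geq N/p$. We claim that $\mathfrak B_p$ meets each coset of $U_p$ in at most $p^{2\eps K}$ points.

Let $T_{a,j}$ be the part of $T$ with $x\equiv a\pmod{p^j}$. Then $T_{0,1}=T_p$, and each other $T_{a,1}$ is a submatrix of $T[qp,q'p]$. Hence $\|T_{a,1}\|_\sigma\leq p^{-\theta}N$ and $\|T_{a,1}B\|_{\sigma/2}\leq p^{-2\theta}N^2$ for every $a$. By (\ref{corr}), at least $p^{2\eps}/2$ classes $a$ satisfy
$$\|T_{a,1}B\|_{\sigma/2}\geq N^2/(2p^2).$$
At least $p^\eps$ of them are nonzero. For such a class put
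$$b_z=N^{-z-1}\|T_{a,1}B^z\|_{\sigma/(z+1)}\qquad(0\leq z\leq\sigma/2-1).$$
H\"older's inequality, applied to $T_{a,1}B^{2z}T_{a,1}^*$, gives $b_z^2\leq b_{z-1}b_{z+1}$. Since $b_0\leq1$, we have $b_z\geq b_1^z$. Taking $z=\sigma/2-1$, we deduce that
$$\|T_{a,1}B^z\|_2\geq\Lambda,\qquad\text{where }\Lambda=p^{-2\sigma}N^{\sigma/2}.$$

The matrix $B$ is constant on a coset $\alpha_0+U_p$. Thus $F(u)=(T-T_p)(\alpha_0+u)B^z$ is a sum of the type considered in Section \ref{sec3}, for the Hilbert--Schmidt norm. The matrix $T[qp^j,q']$ is obtained by stacking the $T_{a,j}$ with $p\nmid a$. So if $\alpha_0+u\in\mathfrak B_p$, then
$$E_j(u)=\|T[qp^j,q']B^z\|_2^2\leq p^{-\theta j}N^\sigma=p^{4\sigma-\theta j}\Lambda^2.$$
The claim follows from Proposition \ref{propA}.

The set $\mathfrak B_p$ is contained in the $U_p$-invariant set on which $\|T_p\|_\sigma\geq Wp^{\theta-1}(L/p)^\theta$. By the claim and the inductive hypothesis,
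$$\operatorname{meas}\mathfrak B_p\leq p^{(2\eps-1)K}(L/p)^2(W_0p^{1-\theta}/W)^{2K}=p^{-2}L^2(W_0/W)^{2K}.$$
Since $(k+3)\sum_{p\in\cP_\nu}1/p\leq1$ for large $M$, the induction closes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\nu=n$, $q=q'=1$ and $X=\max\cA_n\ll P$. If $n\geq2k/\eps$, then $W_0\ll P^{2\eps}$. Integrating the bound of Lemma \ref{lem51}, we find that the $2K$-th moment is
$$\ll P^3(W_0P^\theta)^{2K}\ll P^{(1+7\eps)K}.$$
It remains to replace $\eps$ by $\eps/7$.
\end{proof}

\section{Higher moments and the proof of Theorem \ref{thm3}}\label{sec6}
Put $f_n(\alpha)=|\cA_n|^{-1}\sum_{x\in\cA_n}e(g_\alpha(x))$ and $I_s(n)=\int_{\TT^t}|f_n|^s$. Define
$$\ell_s(n)=nK+\limsup_{M\to\infty}\frac{\log I_s(n)}{\log M},\qquad\Delta_s=\limsup_{n\to\infty}\frac{\ell_s(n)}n.$$
Then $\Delta_s\leq K$, and $\Delta_s$ is nonincreasing in $s$.

\begin{lem}\label{lem61}
If $s\geq\max(2K,C_0k)$ and $0<\beta\leq1/8$, then
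$$\Delta_{s+1}\leq\max(\Delta_s-\beta/8,\ D),\qquad\text{where }D=C_0(\beta^2K+2\beta k).$$
\end{lem}
\begin{proof}
Let $n>2k$ and $\mathfrak L=\{\alpha:|f_n(\alpha)|\geq P^{-\beta/8}\}$. The complement of $\mathfrak L$ contributes at most $P^{-\beta/8}I_s(n)$ to $I_{s+1}(n)$. Below, $\EE_p$ denotes the mean over $p\in\cP_n$.

Let $f_{b,q}$ be the part of $f_n$ with $x\equiv b\pmod q$, and put
$$\Phi_q(\alpha)=q^{1-\beta}\sum_{b\bmod q}|f_{b,q}(\alpha)|^2.$$
For $q\leq P$ we have trivially $\Phi_q\leq P^{o(1)}q^{-\beta}$. Let $\mathcal Q$ be the set of $q\leq P^{1/2}$ that are composed of primes from $\cP_n$, with exponents at most $k$. Put $w(q)=|\cP_n|^{-\omega(q)}$, where $\omega(q)$ is the number of distinct prime factors. Then $\sum_{\mathcal Q}w(q)\ll1$. Define
$$\Gamma=\sum_{q\in\mathcal Q}w(q)\Phi_q,\qquad\Gamma_{p,j}=\sum_{q\in\mathcal Q,\ p\nmid q}w(q)\Phi_{qp^j}\qquad(0\leq j\leq k).$$

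Let $\alpha\in\mathfrak L$. The term $q=1$ shows that $\Gamma\geq P^{-\beta/4}$. Each $q$ has $O(1)$ prime factors, so $\Gamma_{p,0}\geq\Gamma/2$ for all but $O(1)$ primes $p$. Separating the terms with $qp^j>P^{1/2}$, we also find that
\begin{equation}\label{avg}
\EE_p\sum_{j=1}^k\Gamma_{p,j}\ll\Gamma+P^{-\beta/2+o(1)}\ll\Gamma.
\end{equation}
Let $\nu(\alpha,p)$ be the least integer $\nu$ with $1\leq\nu\leq3/(4\beta)$ for which
\begin{equation}\label{class}
\Gamma_{p,0}>0\qquad\text{and}\qquad\Gamma_{p,j}\leq p^{\nu\beta}\Gamma_{p,0}\quad(1\leq j\leq k).
\end{equation}
Put $\nu(\alpha,p)=\infty$ if there is none. By (\ref{avg}), for each $\alpha\in\mathfrak L$ the proportion of $p$ with $\nu(\alpha,p)=\nu$ is $O(M^{-(\nu-1)\beta})$. The proportion with $\nu(\alpha,p)=\infty$ is $O(M^{-1/2})$.

Fix $p$ and a coset $\alpha_0+U_p$. Let $F(u)$ be the vector with coordinates
$$(w(q)q^{1-\beta})^{1/2}f_{b,q}(\alpha_0+u)\qquad(q\in\mathcal Q,\ p\nmid q,\ b\bmod q).$$
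Then $|F|^2=\Gamma_{p,0}$ and $E_j=p^{-(1-\beta)j}\Gamma_{p,j}$. By Proposition \ref{propB}, condition (\ref{class}) holds at no more than $p^{D+C_0(\nu-1)\beta k}$ points of the coset.

Let $I=\int_{\mathfrak L}|f_n|^{s+1}$. Since $f_n(\alpha)=\EE_pf_{n-1}(p*\alpha)$, we have
$$I\leq\EE_p\int_{\mathfrak L}|f_n(\alpha)|^s|f_{n-1}(p*\alpha)|\,d\alpha.$$
Split the pairs $(\alpha,p)$ according to $\nu(\alpha,p)$, and apply H\"older's inequality to each part. As $f_{n-1}(p*\alpha)$ is $U_p$-invariant, this gives
$$I\ll\Big(\max_\nu M^{D-K+(\nu-1)\beta(C_0k-s)}+M^{-s/2}\Big)I_{s+1}(n-1)\ll M^{D-K}I_{s+1}(n-1).$$
Therefore
$$\ell_{s+1}(n)\leq\max\big(\ell_s(n)-\beta n/8,\ \ell_{s+1}(n-1)+D\big),$$
and the lemma follows by induction on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Suppose that $s\geq\max(2K,C_0k)$ and $\Delta_s\leq\Delta$, where $0<\Delta\leq K$. Take $\beta=c\min(\sqrt{\Delta/K},\Delta/k)$ with a small absolute constant $c$, so that $D\leq\Delta/2$. By Lemma \ref{lem61}, increasing $s$ by $O(\sqrt{\Delta K}+k)$ replaces the bound $\Delta$ by $\Delta/2$. Repeating this $O(\log k)$ times, we reach the bound $1/(5k)$ after a total increase of $O(\sqrt{\Delta K}+k\log k)$. These implicit constants are absolute.

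Let $\eps'>0$. If $K\geq C(\eps')k$, with the constant of Theorem \ref{thm2}, then we may start from $\Delta=\eps'K$. Otherwise we start from $\Delta=K<C(\eps')k$. In both cases $\Delta_s\leq1/(5k)$ for some
$$s\leq2K+O\big(\sqrt{\eps'}K+C(\eps')k+k\log k\big).$$
The theorem follows on taking $\eps'$ to be a small multiple of $\eps^2$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec7}
Let $w\geq2K+4$ be an even exponent covered by Theorem \ref{thm3}. It suffices to treat $s\geq w+4k$. Take $n$ large, and define $M$ by $X=2^{n^2}M^{n+1}$. With uniform averages, put
$$\phi(\alpha)=\EE_{m\in\cA_n}\EE_{0<|z|\leq X/m}\,e(g_\alpha(mz)),\qquad\psi(\alpha)=\EE_{0<|x|\leq X}\,e(g_\alpha(x)).$$
By the divisor bound, the coefficients of $\phi$ are at most $X^{o(1)}$ times those of $\psi$. We have $X/m\asymp M$, and $w$ is even. So we may enlarge the range of $z$ to one independent of $m$ and apply Minkowski's inequality. For large $n$, Theorem \ref{thm3} then gives
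\begin{equation}\label{mean}
\int_{\TT^t}|\phi|^w\ll I_w(n)\ll X^{-K+1/(3k)}.
\end{equation}

Let $\grM(Q)$ be the set of $\alpha$ with $\alpha_j=a_j/q+\xi_jX^{-k_j}$, where $q\leq Q$, $(q,a_1,\ldots,a_t)=1$ and $|\xi_j|\leq Q$. It has measure $O(Q^{2t+1}X^{-K})$, and its arcs are disjoint for $Q\ll X^{1/5}$. Put
$$S(a/q)=\frac1q\sum_{x=1}^qe(g_{a/q}(x)),\qquad v(\xi)=\frac12\int_{-1}^1e(g_\xi(x))\,dx.$$
Summation in residue classes shows that on $\grM(Q)$
\begin{equation}\label{approx}
\psi(\alpha)=S(a/q)v(\xi)+O(Q^2/X),\qquad\phi(\alpha)=S(a/q)v(\xi)+O(Q^2/M).
\end{equation}
For the second formula we assume that $Q<M$, so that $(m,q)=1$.

We use three known results.
\begin{enumerate}
\item[(i)] One has $S(a/q)\ll q^{-1/(2k)}$ and $v(\xi)\ll(1+|\xi|)^{-1/k}$, by \cite[Theorems 7.1 and 7.3]{Vau}.
\item[(ii)] One has $\psi\ll X^{-1/(6k^2)}$ outside $\grM(X^{1/5})$, by \cite[Theorem 1.6]{Woo12}.
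\item[(iii)] For even $w\geq2K+4$, the sum $\sum_{a/q\in(\mathbb Q/\mathbb Z)^t}|S(a/q)|^w$ and the integral $\int_{\mathbb R^t}|v|^w$ converge, by \cite[Theorems 1.3, 1.4, 2.4 and 2.5]{ACK}.
\end{enumerate}
Let $Q\ll X^{1/(3k)}$. From (i), (ii) and (\ref{approx}) we obtain
\begin{equation}\label{weyl}
\psi(\alpha)\ll Q^{-1/(2k)}\qquad(\alpha\notin\grM(Q)).
\end{equation}
For $q\leq Q$, the function
$$\Omega_q(\alpha)=\sum_{a\bmod q}\ \prod_{j=1}^t\max\Big(0,\ 1-\frac{X^{k_j}\|\alpha_j-a_j/q\|}{2Q}\Big)$$
has nonnegative Fourier coefficients. It is at most $1$, is supported in $\grM(2Q)$, and is at least $2^{-t}$ on the arcs of $\grM(Q)$ with denominator $q$. Comparing coefficients, and then using (\ref{approx}) and (iii), we get
\begin{equation}\label{prune}
\int_{\grM(Q)}|\phi|^w\ll\sum_{q\leq Q}\int\Omega_q|\phi|^w\ll QX^{o(1)}\int_{\grM(2Q)}|\psi|^w\ll QX^{-K+o(1)}.
\end{equation}

Write $\mathbf c_i\alpha=(c_{i1}\alpha_1,\ldots,c_{it}\alpha_t)$. This map preserves measure. For a constant $C$, it sends $\grM(Q)$ into $\grM(CQ)$, and the complement of $\grM(Q)$ into the complement of $\grM(Q/C)$. Consider
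$$\mathcal N=\int_{\TT^t}\prod_{i\leq w}\phi(\mathbf c_i\alpha)\prod_{w<i\leq s}\psi(\mathbf c_i\alpha)\,d\alpha.$$
It counts solutions of (\ref{sys}) with $0<|x_i|\leq X$, each with a nonnegative weight at most $X^{-s+o(1)}$.

By (\ref{weyl}), the second product is $O(Q^{-2})$ outside $\grM(Q)$. By H\"older's inequality and (\ref{mean}), the complement of $\grM(X^{1/(3k)})$ contributes $O(X^{-K-1/(3k)})$ to $\mathcal N$. Put $Q_0=M^{1/(2t+4)}$. By (\ref{prune}), each set $\grM(2Q)\setminus\grM(Q)$ with $Q_0\leq Q\leq X^{1/(3k)}$ contributes at most $Q^{-1}X^{-K+o(1)}$. On $\grM(Q_0)$ we insert (\ref{approx}), with a total error $O(Q_0^{2t+3}M^{-1}X^{-K})$. Altogether
$$\mathcal N=(\mathfrak S\mathfrak J+o(1))X^{-K},$$
where
$$\mathfrak S=\sum_{a/q\in(\mathbb Q/\mathbb Z)^t}\ \prod_{i=1}^sS(\mathbf c_ia/q),\qquad\mathfrak J=\int_{\mathbb R^t}\prod_{i=1}^sv(\mathbf c_i\xi)\,d\xi.$$

These are the usual singular series and singular integral of (\ref{sys}). They converge absolutely by (iii) and H\"older's inequality. The nonsingular $p$-adic solutions therefore give $\mathfrak S>0$, and a nonsingular real solution, scaled into $(-1,1)^s$, gives $\mathfrak J>0$ (see \cite[\S\S6--7]{Bir}). Thus $\mathcal N\gg X^{-K}$, and (\ref{sys}) has at least $X^{s-K-o(1)}$ solutions with $0<|x_i|\leq X$. \qed

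\end{document}
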